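\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\Pee{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\I{\mathcal I}
\newcommand\m{\mathfrak m}
\newcommand\Xb{\overline X}
\newcommand\Xo{X^\circ}
\newcommand\Hilb{\mathrm{Hilb}}
\newcommand\cs{\mathrm{cs}}
\newcommand\Spec{\mathrm{Spec}\,}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newenvironment{Proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\title{Arbitrary moduli spaces on a Calabi-Yau 3-fold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine, up to nilpotents, all the compact moduli spaces of stable bundles on one Calabi-Yau 3-fold. Every connected projective variety defined over $\Qb$ occurs as an entire connected component, and the same holds for the Hilbert scheme of curves. The nilpotents cannot be removed: a smooth quadric of dimension at least five is not a moduli space of stable sheaves on any Calabi-Yau 3-fold.
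\end{abstract}

\section{Introduction}

Thomas [Th] showed that the unobstructedness theorems of Tian-Todorov and McLean have no direct counterpart for stable bundles on a Calabi-Yau 3-fold. He found a bundle whose component of the moduli space is a thickened point, and asked what takes the place of McLean's theorem. A local answer is now known: the moduli space is a critical locus [Mi, JS]. This leaves the global question of which compact spaces occur.

Many moduli spaces are known to be universal in some sense. Vakil's Murphy's law [Va] realises all singularities over $\Z$ up to smooth factors, and Jelisiejew [Je] realises them up to retraction on a Hilbert scheme of points. These are statements about germs. Globally, every projective variety is a quiver Grassmannian [Rei]. Such constructions do not carry over to a Calabi-Yau 3-fold, where $\mathrm{Ext}^2$ is dual to $\mathrm{Ext}^1$. There every equation comes with a Lagrange multiplier. Wherever the equations of the desired variety are dependent, the multipliers give new deformations, which may lead away from it.

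We show that these deformations can always be obstructed. Let $\omega=e^{2\pi i/3}$, $E=\C/\Z[\omega]$, $A=E^3$ and $\Xb=A/\langle\omega\rangle$. Blowing up the 27 singular points gives Beauville's simply connected Calabi-Yau 3-fold $X$ [Be], with 27 exceptional planes.

\begin{Theorem}\label{main}
Let $V$ be a connected reduced projective scheme defined over $\Qb$. Then $V$ is isomorphic to the reduced scheme underlying
\begin{itemize}
\item a connected component of the Hilbert scheme of $X$, all of whose points are reduced curves, and
\item for any given polarisation, a connected component of the Gieseker moduli space of sheaves on $X$, all of whose points are slope-stable vector bundles.
\end{itemize}
\end{Theorem}

Since $X$ is defined over $\Qb$, so are all such components, and the list is therefore complete. There is no smooth factor and no retraction, and $X$ does not depend on $V$.

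One has to pass to reduced schemes because most singularities are not critical loci. One has to do so even for smooth $V$.

\begin{Theorem}\label{quad}
A smooth quadric of dimension $n\ge5$ is not isomorphic, as a scheme, to a connected component of a moduli space of stable sheaves on any smooth projective Calabi-Yau 3-fold.
\end{Theorem}

So the components supported on these quadrics, which exist by Theorem \ref{main}, are forced by their global geometry to be obstructed.

As in [Th], we work with curves and then pass to bundles. It is not hard to find a family of curves $Z_0\cup Z_v$, $v\in V$, which contains all its small deformations that keep $Z_0$ fixed. The problem is to hold $Z_0$ still. We attach isolated curves with Hilbert scheme $\Spec\C[u]/(u^N)$, $N\gg0$. In effect this adds a high power of a function to the Chern-Simons functional, a device of Iomdin [Io] in singularity theory. The \L ojasiewicz inequality then shows that the new nodes cannot be smoothed.

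Most of the work goes into producing such curves through prescribed points. We build them like the mechanical linkages of Kempe and Kapovich-Millson [KM], using von Staudt's constructions as in Mn\"ev's theorem. Theorem \ref{quad} rests on Kapranov's associativity condition for the Atiyah class [Ka], and is suggested by Toda's noncommutative thickenings [To].

We make no attempt to control the rank or the Chern classes of the bundles. Our proof uses both the elliptic curves of $A$ and one exceptional plane, and we do not know whether Theorem \ref{main} holds on, say, a quintic.

\section{Some rigid curves}

Let $\Xo\subset X$ be the smooth locus of $\Xb$, let $\Omega$ be the holomorphic volume form, and write $\Hilb(W)$ for the analytic germ at $W$ of the Hilbert scheme of $X$. All points, jets and subvarieties that we choose are defined over $\Qb$. A \emph{curve in $\Xo$} is complete and reduced, with planar singularities. It is \emph{unobstructed} if $\Hilb(W)$ is smooth, and \emph{rigid} if its normal bundle $\nu_W$ has no sections. Rigid curves will always be curves in $\Xo$. The letter $Y$ denotes a closed subset of $\Xb$ of dimension $\le1$ which we wish to avoid.

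Fix a very ample $\OO(1)$ on $\Xb$ separating 1-jets at any three points of $\Xo$. Taking invariants on $A$ shows that $H^1(\OO(a))=0=H^2(\OO(a))$ for all $a\in\Z$. So smooth complete intersection curves in $\Xo$ are connected and unobstructed, and deform only as complete intersections.

Suppose two reduced curves $W_1,W_2\subset X$ meet only in \emph{nodes} $p_j$, that is, points where both are smooth, with independent tangent vectors $v_1,v_2$. The condition that their deformations still meet near $p_j$ is one equation $s_j=0$ on $\Hilb(W_1)\times\Hilb(W_2)$, with
$$ds_j(\sigma_1,\sigma_2)=\Omega\big(v_1,v_2,\sigma_1(p_j)-\sigma_2(p_j)\big).$$
Near $p_j$, a deformation of $W_1\cup W_2$ has the form $\{x_1x_2=y_j,\ x_3=0\}$ in suitable coordinates, where $y_j$ is a function on the base. Taking unions gives an isomorphism of complex spaces
\begin{equation}\label{inc}
\{s_j=0\ \forall j\}\ \cong\ \{y_j=0\ \forall j\}\ \subset\ \Hilb(W_1\cup W_2).
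\end{equation}

\begin{Lemma}\label{glue}
Let $W_1,W_2$ be curves in $\Xo$ meeting only in nodes, with the $ds_j$ linearly independent. Then $H^0(\nu_{W_1\cup W_2})=\bigcap\ker ds_j$. If $W_1,W_2$ are unobstructed then so is their union, and the inclusion in (\ref{inc}) is an equality.
\end{Lemma}

\begin{Proof}
A section of $\nu_{W_1\cup W_2}$ restricts to a meromorphic section of $\nu_{W_1}$ with polar parts $(y_j/x_1)\partial_2$, and to one of $\nu_{W_2}$ with polar parts $(y_j/x_2)\partial_1$. Wedge these with any $\sigma_i\in H^0(\nu_{W_i})$. Since $\Omega$ identifies $\Lambda^2\nu_{W_i}$ with the dualising sheaf, the residue theorem gives $\sum y_j\,ds_j=0$. So all $y_j$ vanish, which is the first claim. In the unobstructed case (\ref{inc}) is a smooth subspace with the full tangent space.
\end{Proof}

By a \emph{line} in $A$ we mean a translate of an elliptic subgroup. Its direction is a primitive vector in $\Z[\omega]^3$. A \emph{torsion line} is a translate by a torsion point, and its \emph{order} is its order in the quotient of $A$ by the subgroup. A line $L$ with $\omega L\neq L$ embeds in $\Xo$ as an unobstructed curve with trivial normal bundle, which we also call $L$.

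We use two facts about an irreducible curve in $A$ defined over $\Qb$. Unless it is a torsion line, it contains finitely many torsion points [Ra]. Unless it lies in a proper algebraic subgroup, it meets the union of all torsion lines in a finite set [RV, Theorem 1.7].

\begin{Lemma}\label{anchor}
Let $\ell>3$ be prime, let $\beta\ne\gamma$ lie in $E[\ell]$, and set $L_1=E\times\{(\beta,\gamma)\}$. Suppose that every torsion line parallel to $L_1$ in the preimage $\widetilde Y\subset A$ of $Y$ has order prime to $\ell$. Then $L_1$ is a component of a rigid curve whose other components are torsion lines missing $Y$. Those parallel to a coordinate axis have order $m$, a prime which can be taken arbitrarily large.
\end{Lemma}

\begin{Proof}
Let $\mathcal T$ be a finite $\omega$-invariant set consisting of the $\omega^jL_1$, the torsion lines in $\widetilde Y$, and some torsion lines not parallel to an axis. We choose the last so that, for each other component of $\widetilde Y$ lying in a torsion coset of an abelian surface, one such coset contains one of them.

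Take a large prime $m\equiv1\bmod3$ and an eigenspace $\mathbb F\cong\mathbb F_m$ of $\omega$ on $E[m]$. Each line below passes through a torsion point $t$ whose $m$-primary part lies in $\mathbb F^3$. Its \emph{shadow} is the affine line in $\mathbb F^3$ through that part, with the reduced direction. If lines through $t,t'$ with directions $v,v'$ meet, or lie in one coset of an abelian surface, then
\begin{equation}\label{det}
\det(v,v',t-t')=0\ \in E.
\end{equation}
So neither happens if their shadows are skew. The shadows of $\mathcal T$ pass through the origin, and that of $L_1$ is the first axis $\lambda_1$.

Choose lines $\lambda_2,\lambda_3\subset\mathbb F^3$ parallel to the second and third axes. For a general choice the six lines $\omega^j\lambda_2,\omega^j\lambda_3$ are skew to each other and to the shadows of $\mathcal T$, except for parallel pairs, which are distinct. Let $L_i\supset\lambda_i$ be the line in $A$ with direction $e_i$.

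Next choose, one at a time, transversals $\mu_1,\mu_2,\mu_3$ to $(\lambda_1,\lambda_2,\lambda_3)$ and $\mu_4,\mu_5,\mu_6$ to $(\lambda_1,\omega\lambda_2,\omega^2\lambda_3)$. The transversals to a skew triple form a ruling of a quadric. Any fourth line coplanar with a member of the triple is not in the opposite ruling, so it is coplanar with at most two transversals. Hence, as $m$ is large, we can take $\mu_k$ skew to all shadows of $\mathcal T$, all $\omega^j\lambda_i$ and all $\omega^j\mu_{k'}$ with $k'\ne k$, apart from its own triple. We can also assume that it misses the origin and that its direction has no zero entry.

Lift this direction to $w\in\Z^3$ with pairwise coprime entries and $w\equiv(0,1,1)\bmod\ell$. Such lifts are Zariski dense by Dirichlet's theorem. So we may assume that the vectors $(w_2w_3,w_1w_3,w_1w_2)$ are independent for $k=1,2,3$, and also for $k=4,5,6$. Let $M_k$ be the line with direction $w$ through $(0,\beta,\gamma)+\mu_k$.

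By coprimality, the kernel of $\det(e_i,w,\cdot)$ is the direct product of the elliptic subgroups with directions $e_i$ and $w$. Checking (\ref{det}) on $\ell$- and $m$-primary parts therefore shows that $M_k$ meets each line of its triple, $(L_1,L_2,L_3)$ or $(L_1,\omega L_2,\omega^2L_3)$, exactly once. If $M_k$ meets $E\times\{(\beta',\gamma')\}\in\mathcal T$, then by (\ref{det}) the $\ell$-primary part of $\beta'-\gamma'$ is $\beta-\gamma$. This holds only for $L_1$. Thus our nine lines form a curve in $\Xo$ with exactly 18 nodes, and the eight new lines miss $\mathcal T$.

The new lines lie in none of the chosen cosets, so they meet them only in torsion points. By the two facts above, their intersection with $\widetilde Y$ lies in a finite set independent of $m$. They contain no torsion point of order prime to $m$, and a non-torsion point lies on at most one torsion line. So for large $m$ they miss this finite set.

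It remains to prove rigidity. The nine lines have 18 moduli, so by Lemma \ref{glue} it suffices to show that the 18 forms $ds_j$ have no common kernel. Suppose $L_i$ is displaced by $a_i=(a_{ij})\in\C^3/\C e_i$. Since $\sum_iw_i\det(e_i,w,\cdot)=0$, the three conditions on $M_k$, for $k\le3$, imply
$$w_2w_3(a_{21}-a_{31})+w_1w_3(a_{32}-a_{12})+w_1w_2(a_{13}-a_{23})=0.$$
So the three brackets vanish. Using $k\ge4$, they also vanish with $a_2,a_3$ replaced by $\omega a_2,\omega^2a_3$. Hence all $a_i=0$, and then the $M_k$ cannot move either.
\end{Proof}

Call a curve in $\Xo$ \emph{plain} if its components are smooth of genus $\ge2$, and each of the three coordinate projections $\Xb\to E^2/\langle\omega\rangle$ is injective on it away from a finite set. This is an open condition on the components. The projections are generically finite on any irreducible ample surface. So a general curve in a very ample linear system on such a surface is plain, as is its union with a given plain curve that it meets in nodes. For sufficiently ample systems the same holds with finitely many assigned smooth base points.

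The next result lets a rigid curve constrain another curve without being part of the final configuration.

\begin{Proposition}\label{pin}
Let $W\not\subset Y$ be a plain smooth complete intersection. Let $R_1,\dots,R_n$ be rigid curves, each meeting $W$ in a single node $q_i$, with the $ds_i$ independent on $H^0(\nu_W)$. (The $q_i$ need not be distinct, and the $R_i$ may meet each other in any way.) Let $\mathcal U$ be a locally closed subvariety of the Hilbert scheme containing every small deformation of $W$ that meets all the $R_i$.

Then there is a rigid curve $W'\cup W''$ with $W'\in\mathcal U$, where $W''$ misses the $q_i$ and has no component in $Y$. If no $R_i$ has a component in $Y$, we can take $W''$ to miss $Y$.
\end{Proposition}

\begin{Proof}
We first replace each $R=R_i$ by a linked curve. The line bundle $\OO_W(-1)(q_i)$ has no sections. Adding general points gives a reduced divisor $Q\ni q_i$ with $H^*(\OO_W(-1)(Q))=0$. Let $D$ be the disjoint union of $R$ and a general complete intersection through each added point. Then $D$ is unobstructed and meets $W$ in the nodes $Q$.

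For $a\gg0$ a general surface $\Sigma\in|\OO(a)|$ containing $W\cup D$ is smooth and lies in $\Xo$, because $W\cup D$ has planar singularities [AK]. Let $Z$ be a general member of the very ample system $|\OO_\Sigma(a+1)(-D)|$. It meets $W$ in nodes $p_j$, and $\OO_W(a)(-\sum p_j)\cong\OO_W(-1)(Q)$. So evaluation gives
\begin{equation}\label{ev}
H^0(\OO_W(a))\ \cong\ \bigoplus\nolimits_j\C_{p_j}.
\end{equation}

For $a\gg0$ the deformations of the triple $(D,\Sigma,Z)$ form a smooth space. We claim that its tangent space surjects onto $H^0(\nu_Z)$. We have $K_\Sigma=\OO_\Sigma(a)$, and $H^1(\OO_\Sigma(b)(-D))=0$ for $b=a,a+1$, since $H^1(\I_D(b))=0=H^2(\OO(b-a))$. By Serre duality
$$H^1(\OO_\Sigma(a)(-Z))=0=H^1(\OO_\Sigma(D)).$$
By the first vanishing, any first order deformation $Z_\epsilon$ lies on a deformation $\Sigma_\epsilon$. By the second, the section defining $D$ extends to $\OO_{\Sigma_\epsilon}(a+1)(-Z_\epsilon)$. This proves the claim. So $Z$ is unobstructed, and all its small deformations come from triples.

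Given first order deformations of the triple and of $W$, the equation of $\Sigma_\epsilon$ restricts on $W_\epsilon$ to $\epsilon\eta$, with $\eta\in H^0(\OO_W(a))$. Up to nonzero constants, the values of $\eta$ on $Q$ are the forms $ds$ for the nodes of $W\cup D$, and its values at the $p_j$ are those for $W\cup Z$. The values on $Q$ can be prescribed by moving $W$ and the added curves. Any $\eta$ vanishing on $Q$ is obtained by moving $\Sigma$ with $W,D$ fixed. So every $\eta$ occurs.

Do this for each $i$, obtaining disjoint curves $Z_i$. By our hypothesis on the $ds_i$, the $\eta_i$ can be prescribed simultaneously. By (\ref{ev}) and Lemma \ref{glue}, the curve $U=W\cup\bigcup Z_i$ is unobstructed and its nodes persist under deformation. In a small deformation $W'\cup\bigcup Z_i'$, the surface $\Sigma_i'$ contains $W'\cap Z'_i$, so it contains $W'$ by (\ref{ev}). It also contains $R_i$, which is rigid. As $W$ and $R_i$ cross transversally in $\Sigma_i$, it follows that $W'$ meets $R_i$. Thus $W'\in\mathcal U$.

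Being general, the $Z_i$ miss the $q_i$ and do not lie in $Y$. If no $R_i$ has a component in $Y$ then $\Sigma_i\cap Y$ is finite, and they miss $Y$. So we have a smooth variety $\mathcal H$, \'etale over the Hilbert scheme, parametrising plain curves $U_h$ with all the required properties except rigidity.

We now cut $\mathcal H$ down to a point. Take $0\ne\sigma\in T_h\mathcal H$ and a general point $x$ of a component of $U_h$ on which $\sigma\neq0$. Some axis, say $e_1$, is not in the span of $T_xU_h$ and $\sigma(x)$. Since $U_h$ is plain, the line through $x$ with direction $e_1$ meets it only at $x$. These conditions are open in $(h,x)$, and they make the projection along $e_1$ a submersion from the universal curve. So a general line $\Gamma$ with direction $e_1$ misses $Y$ and the $q_i$, and meets some $U_h$ in a single node with $ds\ne0$ on $T_h\mathcal H$. The lines of Lemma \ref{anchor} with $\ell$ large are Zariski dense, so we take $\Gamma$ to be one of them.

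Replace $\mathcal H$ by a neighbourhood of $h$ in the hypersurface of curves meeting $\Gamma$, and repeat. We end with one curve $U_h$ and disjoint lines $\Gamma_k$, of distinct large prime orders $\ell_k$, whose forms $ds_k$ are a basis of $H^0(\nu_{U_h})^*$. Apply Lemma \ref{anchor} to each $\Gamma_k$ in turn, with $m>\max\ell_k$, avoiding $Y$, the $q_i$ and all other curves chosen so far. The union is rigid by Lemma \ref{glue}.
\end{Proof}

\section{Rigid curves through every point}

\begin{Proposition}\label{all}
Given $q\in\Xo(\Qb)$, a finite jet of a smooth curve at $q$, and any $Y$, there is a rigid curve which is smooth at $q$, has that jet, and misses $Y\setminus\{q\}$.
\end{Proposition}

Call $q$ \emph{good} if two rigid curves are smooth at $q$ with different tangents. Good points are Zariski dense, by Lemma \ref{anchor} applied to two axis-parallel lines through a point of $A[\ell]$ with distinct coordinates. We will show that every point is good.

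\begin{Lemma}\label{good}
(a) If $q$ is good and $\Pi\subset T_qX$ is a plane, there is a rigid curve which is smooth at $q$, transverse to $\Pi$, and misses $Y\setminus\{q\}$.

(b) Let $\Gamma$ be an unobstructed curve in $\Xo$, with no component in $Y$, in which good points are dense. Then $\Gamma$ lies in a rigid curve whose other components miss $Y$.
\end{Lemma}

\begin{Proof}
(a) Let $R_1,R_2$ be the two rigid curves, and $W$ a general complete intersection of large degree through $q$. Its small deformations meeting $R_1$ and $R_2$ form a smooth locus of codimension 2, so they are exactly those passing through $q$. Proposition \ref{pin} gives a rigid curve, smooth at $q$ and transverse to any given plane, with no component in $Y$. Use two such curves in place of $R_1,R_2$ and apply the proposition again.

(b) Given $0\ne\sigma\in H^0(\nu_\Gamma)$, pick a good smooth point $x\notin Y$ of $\Gamma$ with $\sigma(x)\ne0$. By (a), attach a rigid curve at $x$ transverse to the span of $T_x\Gamma$ and $\sigma(x)$. By Lemma \ref{glue} this lowers $h^0(\nu)$ by one. Repeat.
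\end{Proof}

Call $S\in|\OO(1)|$ \emph{good} if it has isolated singularities and is the only member of $|\OO(1)|$ containing the good points of its smooth locus. Good surfaces are Zariski dense in $|\OO(1)|$.

\begin{Lemma}\label{two}
If $S,S'$ are good and $S\cap S'$ is a reduced curve, then good points are dense in $S\cap S'$.
\end{Lemma}

\begin{Proof}
Choose a set $F$ of $h^0(\OO(1))-1$ good smooth points of $S$ which determine $S$. Let $W=S\cap T$, for $T$ a general surface of large degree through $F$. Then $H^0(\nu_W)\to\nu_W|_F$ is onto. At each point of $F$ take two rigid curves as in Lemma \ref{good}(a), otherwise missing $W\cup Y$, whose tangents span $\nu_W$ there. A small deformation of $W$ meeting all of them passes through $F$, so it lies in $S$. Proposition \ref{pin} now gives:

(i) Any nonempty Zariski open set of such curves $S\cap T$ has a member lying in a rigid curve whose other components miss $Y$.

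Suppose a rigid curve $R$ meets $S$ in a finite set disjoint from $F$, and crosses it transversally at $q$. Take $T$ through $q$ as well, and add $R$ to the list of rigid curves. The forms $ds$ remain independent, and a nearby curve in $S$ meeting $R$ passes through $q$. So there is a rigid curve tangent to $S$ at $q$ and smooth there. Thus:

(ii) Every such point $q$ is good.

Apply (ii) to the curves of Lemma \ref{anchor}, taking for $Y$ the union of $F$ and an ample curve in $S$. This shows that good points are dense in $S$, and likewise in $S'$. So we may choose $F$, and the corresponding $F'\subset S'$, disjoint from $S\cap S'$.

Now use (i) with $Y=(S\cap S')\cup F'$. The resulting rigid curve misses $F'$. It has no component in $S'$, because $S\cap S'$ is ample there. We can make it cross $S'$ transversally at a point of any given nonempty open subset of $S\cap S'$. That point is good by (ii) for $S'$.
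\end{Proof}

\noindent\emph{Proof of Proposition \ref{all}.}
It is enough to show that every $q$ is good, since Lemma \ref{good}(b) then applies to a general complete intersection with the given jet.

Four general sections $x_0,\dots,x_3$ of $\OO(1)$ define a finite map $\phi\colon\Xb\to\Pee^3$. The preimage of \emph{every} plane has isolated singularities, and the preimage of \emph{every} line is reduced. To see this, fix seven ample surfaces in $\Xo$, no four of which meet. A curve of singular points would contain three distinct points of their union. For a surface, or for the base curve of a pencil, this has codimension at least $3(4-2)=6$. But planes and lines in $\Pee^3$ have only 3 and 4 moduli.

It follows that the branch locus $B\subset\Pee^3$, in which we include the images of the singular points, contains no line. Write $x,y,z$ for $x_1/x_0,x_2/x_0,x_3/x_0$. By generality $x_0(q)\ne0$ and $\phi(q)\notin B$. Also the line $x_0=x_3=0$, and the axis-parallel lines through $\phi(q)$, have smooth preimages in $\Xo$. We take the four surfaces $x_i=0$ to be good, and scale the $x_i$ so that $[1:1:1:1]\notin B$ is the image of a good point.

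Call a plane good if its preimage is good. Call a curve in $\Pee^3$ good if good points are dense in its preimage. We have three rules.
\begin{enumerate}
\item Two good planes meet in a good line, by Lemma \ref{two}.
\item A plane containing two good lines is good. So is a plane containing a good line and, off that line and $B$, the image of a good point. This is because the members of $|\OO(1)|$ containing the preimage of a line form a pencil.
\item Suppose two good plane curves cross smoothly, with different tangents, at a point outside $B$, and that their preimages are curves in $\Xo$. Then all preimages of that point are good, by Lemma \ref{good}(b).
\end{enumerate}

By rules 1 and 2 the planes $x_i=x_j$ are good. So through each coordinate vertex there are four good planes in general position. By von Staudt's constructions, all planes over $\Q$ through that vertex are good. Every line over $\Q$ is the intersection of two such planes, so all lines and planes over $\Q$ are good. Rule 3, applied to two general rational lines, shows that the preimages of rational points outside $B$ are good.

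Let $\alpha\in\Qb$ have minimal polynomial $f$, and let $b\in\{0,1\}$. For all but finitely many $c\in\Q$ the plane $z=c$ has smooth preimage in $\Xo$, and $(\alpha,b,c)\notin B$. The curves $\{y=b+f(x),\,z=c\}$ and $\{y=b,\,z=c\}$ have dense rational points, so they are good. They cross at $(\alpha,b,c)$. By rule 3, the line $\{x=\alpha,\,y=b\}$ is therefore good, and by rule 2 so is the plane $x=\alpha$.

The same applies to $y$ and $z$, making the symmetric generality assumptions. So the axis-parallel lines through $\phi(q)$ are good, and $q$ is good by rule 3. \hfill$\square$

\section{Bundles and their Chern-Simons invariants}

Fix a very ample line bundle $L$ on $X$. For a reduced curve $C\subset X$ and $k\gg0$, define $K_C$ by
$$0\to K_C\to H^0(\I_C\otimes L^k)\otimes\OO_X\to\I_C\otimes L^k\to0.$$

\begin{Lemma}\label{bundle}
Fix a Hilbert polynomial. For $k\gg0$, the map $C\mapsto K_C$ is an open immersion from the Hilbert scheme of reduced curves to the moduli scheme of slope-stable vector bundles.
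\end{Lemma}

\begin{Proof}
Since $C$ is Cohen-Macaulay, $K_C$ is locally free. Rekuski [Rek, Theorem A] proves that the kernel of the evaluation map of a globally generated torsion-free sheaf of rank one is slope-stable, provided its $h^0$ and degree satisfy two inequalities. He also shows that these hold for all large twists. So one $k$ works for all $C$.

As $H^1(\OO_X)=0$, the deformations of $C$ and of $\I_C$ agree [PT, Theorem 2.7]. Finally, $K_C[1]$ is the spherical twist of $\I_C\otimes L^k$ about $\OO_X$. This twist is an autoequivalence [ST], so it is injective on isomorphism classes and identifies deformation functors. (Compare Toda's observation in the addendum to [Th].)
\end{Proof}

An \emph{$e$-arc} is a flat family over $\C[\tau]/(\tau^e)$. The following invariant is the restriction of Joyce's d-critical structure [Jo] to an $e$-arc. What we need is that it is additive.

\begin{Lemma}\label{cs}
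Each $e$-arc $C_\tau$ of reduced curves in $X$ has an invariant $\cs(C_\tau)\in\C[\tau]/(\tau^{2e})$ with these properties.

(a) For each $C$ there is a holomorphic function $f$ near $0\in T_C\Hilb$, vanishing to order $\ge3$, with $\Hilb(C)\cong\mathrm{Crit}(f)$. For any $e$-arc based near $C$, and any holomorphic arc $\gamma$ in $T_C\Hilb$ extending it, $\cs=f(\gamma(\tau))\bmod\tau^{2e}$.

(b) If $C_\tau$ and $R_\tau$ meet in one node, and $s=0\bmod\tau^e$, then $\cs(C_\tau\cup R_\tau)=\cs(C_\tau)+\cs(R_\tau)$.
\end{Lemma}

\begin{Proof}
An $e$-arc of vector bundles is given by an operator $\bar\partial+a$, where $a$ is a polynomial in $\tau$ with $a(0)=0$ and $F_a=\bar\partial a+a\wedge a\equiv0\bmod\tau^e$. Set
$$\cs=\int_X\mathrm{tr}\big(\tfrac12a\wedge\bar\partial a+\tfrac13a\wedge a\wedge a\big)\wedge\Omega\mod\tau^{2e}.$$
The first variation is $\int\mathrm{tr}(\delta a\wedge F_a)\wedge\Omega$. So $\cs$ depends only on $a\bmod\tau^e$, and it is gauge invariant by the Bianchi identity. It vanishes if the family extends to all orders, since its $\tau$-derivative does.

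It is additive in short exact sequences, where $\bar\partial$ and $a$ are block triangular. Using finite locally free resolutions, it therefore extends additively to $e$-arcs of coherent sheaves. It is unchanged by tensoring with $L$. Put $\cs(C_\tau)=\cs(\OO_{C_\tau})=\cs(K_{C_\tau})$.

The Kuranishi space of a simple bundle is the critical locus of the restriction of this functional to the Kuranishi slice, and the universal family is given by the operators $\bar\partial+a$ of the slice; see [Mi] and [JS, Theorem 5.4 and its proof]. With Lemma \ref{bundle} this gives (a).

For (b), use the sequence $0\to\OO_{C_\tau\cup R_\tau}\to\OO_{C_\tau}\oplus\OO_{R_\tau}\to\OO_{p_\tau}\to0$. The last term has $\cs=0$, since pulling back a resolution of the diagonal gives it a resolution which extends to all orders.
\end{Proof}

\section{Obstructed curves}

A \emph{tail of length} $N\ge2$ is a curve $R$ in $\Xo$ with $\Hilb(R)\cong\Spec\C[u]/(u^N)$. We show that long tails cannot be smoothed into curves that they meet, and then we construct them.

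\begin{Lemma}\label{res}
Let $W$ be a curve in $\Xo$ meeting a reduced curve $C$ in a single node. Take a deformation of $W\cup C$ over a disc in which $y$ has finite order $e$, so that modulo $\tau^e$ it is a union $W_\tau\cup C_\tau$. Suppose that $W_\tau$ extends to an $(e+j)$-arc, where $1\le j\le e$. Then $\Omega(v_W,v_C,\sigma)\equiv0\bmod\tau^j$ at the node, for every section $\sigma$ of $\nu_{W_\tau}$ over $\C[\tau]/(\tau^j)$.
\end{Lemma}

\begin{Proof}
Away from the node, the given deformation is a second extension of $W_\tau$ to order $e+j$. The two differ by $\tau^e\rho$, where $\rho$ is a section of $\nu_{W_\tau}$ over $\C[\tau]/(\tau^j)$. At the node $\rho$ has polar part $(\tau^{-e}y/x_1)\partial_2$, and $\tau^{-e}y$ is a unit. Apply the residue theorem to $\rho\wedge\sigma$.
\end{Proof}

\begin{Proposition}\label{cut}
Let $\mathcal V$ be a compact set of reduced curves in the Hilbert scheme of $X$. There is an $N_0$ with the following property. Let $R$ be a tail of length $N>N_0$ meeting $C\in\mathcal V$ in a single node, with $ds\ne0$ on $H^0(\nu_R)$. Then $C'\mapsto C'\cup R$ is an isomorphism
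$$\{C'\in\Hilb(C):C'\cap R\ne\emptyset\}_{\mathrm{red}}\ \cong\ \Hilb(C\cup R)_{\mathrm{red}}.$$
\end{Proposition}

\begin{Proof}
Near a zero, any holomorphic function satisfies the \L ojasiewicz inequality $|f|^\theta\le c|df|$ for some $\theta<1$ [Lo]. Cover $\mathcal V$ by finitely many charts from Lemma \ref{cs}(a) on which this holds with the same $\theta$. Along an extension of an $e$-arc in $\mathrm{Crit}(f)$, the order of $df$ is at least $e$, so that of $f$ is at least $e/\theta$. Choose $N_0$ with $1+1/N_0<1/\theta$.

By (\ref{inc}) it suffices to show that $y=0$ on every disc through $C\cup R$. Suppose instead that $y$ has finite order $e$. We get $e$-arcs $C_\tau$ and $R_\tau$, the latter given by a polynomial $u(\tau)$ with $u^N\equiv0\bmod\tau^e$. By Lemma \ref{res} with $j=1$, the arc $R_\tau$ does not extend to an $(e+1)$-arc. So $u$ has order exactly $e/N$.

The function of Lemma \ref{cs}(a) for $R$ is a unit times $u^{N+1}$. Hence $\cs(C_\tau)=-\cs(R_\tau)$ will have order exactly $e(1+1/N)<2e$; the equality holds by Lemma \ref{cs}(b), because the union extends over a disc and so has $\cs=0$. But this order must be at least $e/\theta$, a contradiction.
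\end{Proof}

\begin{Lemma}\label{wire}
Let $W\not\subset Y$ be a smooth complete intersection in $\Xo$, and $W_t$ an $(m+1)$-arc whose first order term $\sigma$ is nowhere zero. Then $W$ lies in an unobstructed curve $W^+$ in $\Xo$, whose other components miss $Y$, such that $\Hilb(W^+)$ is a disc with a coordinate $t$ along which $W$ moves as $W_t\bmod t^{m+1}$.
\end{Lemma}

\begin{Proof}
The only sections of $\nu_W$ everywhere parallel to $\sigma$ are its multiples. So there are points $x_i\in W\setminus Y$ for which the forms $\sigma'\mapsto(\sigma\wedge\sigma')(x_i)$ are independent, with common kernel $\C\sigma$. Extend each $x_i$ to a section of $W_t$. This is the jet of a smooth curve transverse to $W$. By Proposition \ref{all}, attach disjoint rigid curves having these jets. They meet $W_t$ modulo $t^{m+1}$, and Lemma \ref{glue} finishes the proof.
\end{Proof}

Suppose $W$ has large degree and meets a curve $R$ in a single node. Holding $R$ fixed, $s$ is a submersion on $\Hilb(W)$, and a general $\sigma\in\ker ds$ is nowhere zero. So for any $m\ge2$ we can choose $W_t$ with $s=t^m$ and with this first order term. Taking $Y\supset R$, we then say that $W^+$ has \emph{contact of order $m$} with $R$.

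\begin{Lemma}\label{seed}
There is a tail missing any given $Y$.
\end{Lemma}

\begin{Proof}
Take a rigid curve $R$, and $W^+$ having contact of order 2 with it, both missing $Y$. Let $D=W^+\cup R$. By (\ref{inc}), the subspace $y=0$ of $\Hilb(D)$ is $\Spec\C[t]/(t^2)$. So $h^0(\nu_D)$ is 1 or 2.

Suppose it is 1. If $\Hilb(D)$ were smooth, then $t$ would lift to a coordinate on it and $y$ would have order 2. Apply Lemma \ref{res} to $W^+$, with $e=j=2$ and the section $\partial/\partial t$. It gives $ds/dt\equiv0\bmod t^2$, contradicting $s=t^2+O(t^3)$. So $D$ is a tail.

Suppose it is 2. Then $t,y$ are minimal coordinates on $\Hilb(D)$, and they satisfy a relation $t^2+y(\cdots)=0$ of order exactly 2. So the function $f$ for $D$ has a nonzero cubic term $f_3$. The space $H^0(\nu_D)$ is spanned by $\sigma$ and a section $\sigma'$ which has a pole on $W$ at the node. Either $\sigma\wedge\sigma'\ne0$ on $W$, or $\sigma'/\sigma$ is nonconstant. In both cases the forms $ds$ for nodes at general points of $W$ have infinitely many different kernels in $H^0(\nu_D)$.

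By Proposition \ref{all}, attach a rigid curve missing $Y$ so that $f_3\ne0$ on the line $\ker ds$. By Lemma \ref{glue} this line is the tangent space to the Hilbert scheme of the union. The corresponding 2-arc has $\cs\ne0$ by Lemma \ref{cs}. So that Hilbert scheme is not smooth, and the union is a tail.
\end{Proof}

\begin{Proposition}\label{tail}
Let $p\in\Xo(\Qb)$, let $\Pi\subset T_pX$ be a plane, and let $0\ne v\in\Pi$. There are arbitrarily long tails $R$ which miss $Y\setminus\{p\}$, are smooth at $p$ and transverse to $\Pi$, and whose first order deformation $\sigma$ has $\Omega(v,v_R,\sigma(p))\ne0$.
\end{Proposition}

\begin{Proof}
We may assume $p\in Y$. Take a tail $R_0$ missing $Y$, with Hilbert scheme $\Spec\C[u]/(u^n)$. Let $W$ be a general complete intersection of large degree through $p$ and through a general point of a component of $R_0$ that moves to first order. At that node $\partial s/\partial u\ne0$. Choose $W^+$ having contact of order $m\ge2$ with $R_0$, with $\sigma$ general, and put $R=R_0\cup W^+$.

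By Lemma \ref{glue}, $H^0(\nu_R)=\C\sigma$. The equation $s=0$ says that $u$ is a unit times $t^m$. So (\ref{inc}) embeds $\Spec\C[t]/(t^{mn})$ in $\Hilb(R)$. On this arc $W^+$ contributes nothing to $\cs$, while $R_0$ contributes a unit times $t^{m(n+1)}$. This is nonzero modulo $t^{2mn}$ because $n\ge2$. So $\Hilb(R)$ is not smooth, and $R$ is a tail of length at least $mn$.
\end{Proof}

\section{An arbitrary moduli space}

Fix an exceptional plane $P\subset X$. We first describe $V$ as a family of curves in $P$. As in [Rei], its equations are encoded by a linear condition on tensors of rank one.

\begin{Lemma}\label{plane}
There are a finite subscheme $\Xi\subset P$, integers $n,c$, and an embedding $V\subset|\OO_P(n)|$, written $v\mapsto Z_v$, such that every $Z_v$ is reduced and meets $\Xi$ in length $c$. Moreover every curve near $V$ which meets $\Xi$ in length $\ge c$ belongs to $V$.
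\end{Lemma}

\begin{Proof}
Embed $V$ in $\Pee^g$, $g\ge1$, so that it is cut out by quadrics, and let $\widehat V\subset\C^{g+1}$ be the cone. Take affine coordinates $x,y$ at a point $o\in P$, with maximal ideal $\m$. Write $S^j$ for the forms of degree $j$ in $x,y$. Put $r=g+2$, $M=2r+1$ and $d=gM$.

Let $\Lambda\subset S^d$ be spanned by the monomials $\lambda_i=x^{iM}y^{(g-i)M}$. Multiplication $\Lambda\otimes S^j\to S^{d+j}$ is injective for $j\le2r$. Write $S^r=U_0\oplus U_1$ with $U_0=\langle x^r,y^r\rangle$. Choose isomorphisms $w\mapsto t_w$ and $w\mapsto u_w$ from $\C^{g+1}$ to $\Lambda$ and $U_1$. For $t\in S^d$ set
$$I=\Lambda U_0+\langle t_vu_v:v\in\widehat V\rangle\subset S^{d+r},\qquad U(t)=\{u\in S^r:tu\in I\}.$$
A nonzero tensor $w\otimes w'$ lies in the span of the $v\otimes v$ exactly when $w'\in\C w$ and $w\in\widehat V$. So for $w\neq0$ the space $U(t_w)$ contains $U_0$, and has dimension 3 if $w\in\widehat V$ and 2 otherwise.

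Now let $t\in S^d$ be near some $t_v\ne0$, with $\dim U(t)\ge3$. Then $U(t)$ is near $U(t_v)$, so it contains coprime forms $u_1,u_2$. Write $tu_j=\sum_i\lambda_ig_{ij}$ with $g_{ij}\in S^r$. Injectivity for $j=2r$ gives $g_{i1}u_2=g_{i2}u_1$, so $g_{i1}\in\C u_1$ and $t\in\Lambda$. Hence $t=t_w$ for some $w\in\widehat V$.

Let $\xi$ be the scheme at $o$ with ideal $J=I+\m^{d+r+1}$. Its intersection with a curve $\{F=0\}$ has length $\dim\{G:FG\in J\}/J$. If $F$ has multiplicity $d$ and leading form $F_d$, this is $\dim(\m^{r+1}/J)+\dim U(F_d)$. If $F$ has smaller multiplicity, it is at most $\dim(\m^{r+1}/J)$.

It remains to make $F$ determined by $F_d$, and reduced. For $n\gg0$ consider the polynomials of degree $\le n$ in $\m^d$. Let $\kappa$ be the dimension of the kernel of $F\mapsto F_d$. In each fibre of this map the nonreduced curves have codimension at least $g+1$. Indeed, fix $2g+2$ general lines. A nonreduced curve is singular at $g+1$ distinct points of their union. For $n\gg0$ each such point imposes three independent conditions and has one modulus.

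So the nonreduced $F$ with $F_d\in\{t_v:v\in\widehat V\}$ form a cone of dimension $\le\kappa$. The polynomials vanishing at $\kappa$ general points of $P$ meet this cone, and the kernel, only in $0$. They therefore map isomorphically onto $S^d$. Let $Z_v$ be the curve corresponding to $t_v$, and let $\Xi$ be the union of $\xi$ and these points.

By semicontinuity, a curve near $Z_v$ whose total intersection length is at least that of $Z_v$ has the same length at every point of $\Xi$. So it passes through the $\kappa$ points, has multiplicity $d$ at $o$, and has $\dim U(F_d)=3$. It therefore belongs to $V$.
\end{Proof}

There is a reduced curve $Z_0\subset X$, every component of which meets $\Xo$, with $Z_0\cap P=\Xi$ as schemes. To find it, note that the triple cover of $X$ branched along the exceptional planes gives a line bundle $\mathcal L$ restricting to $\OO_P(1)$. The entries of a Hilbert-Burch matrix for $\Xi$ lift to sections of bundles $\mathcal L^e(b)$, for $b\gg0$. This is because $\mathcal L^e(-P)$ has no first direct image on $\Xb$, by the theorem on formal functions. The sections vanishing on $P$ generate over $\Xo$. So on $\Xo\cup P$ a general lift drops rank along a Cohen-Macaulay curve which is smooth in $\Xo$ and meets $P$ in $\Xi$. Let $Z_0$ be its closure.

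The reduced curves $C_v=Z_0\cup Z_v$ form a flat family over $V$, because $Z_0\cap Z_v=\Xi\cap Z_v$ has constant length. This family embeds $V$ in the Hilbert scheme. Indeed, over its reduced image the sheaves $\I_{Z_0}/\I_{C_v}$ form a flat family on $P$, and taking their Fitting supports $Z_v$ gives the inverse.

\begin{Lemma}\label{fix}
Let $C_\tau$ be a deformation of some $C_v$ over a disc. If every $C_\tau$ contains $Z_0$, then $C_\tau\in V$ for small $\tau$.
\end{Lemma}

\begin{Proof}
The effective cycle $[C_\tau]-[Z_0]$ has degree zero against $\OO(1)$ and tends to $[Z_v]$. So it is a curve $Z_\tau\subset P$ near $Z_v$, and is reduced. Since $C_\tau$ contains $Z_0\cup Z_\tau$ and has the same cycle,
$$\chi(\OO_{Z_0})+\chi(\OO_{Z_v})-c=\chi(\OO_{C_\tau})\ \ge\ \chi(\OO_{Z_0})+\chi(\OO_{Z_\tau})-\mathrm{length}(\Xi\cap Z_\tau).$$
By Lemma \ref{plane}, $Z_\tau\in V$. Then equality holds, so $C_\tau=Z_0\cup Z_\tau$.
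\end{Proof}

\noindent\emph{Proof of Theorem \ref{main}.}
We choose disjoint tails $R_1,R_2,\dots$, each meeting $Z_0$ in a single node. They lie in $\Xo$, so they miss every $Z_v$. Let $H_j$ be the reduced closed subscheme of the Hilbert scheme of the $C_v$ consisting of subschemes which meet all of $R_1,\dots,R_j$. We require that
\begin{equation}\label{ind}
C\mapsto C\cup R_1\cup\dots\cup R_j
\end{equation}
identifies the germ of $H_j$ at each $C_v$ with a germ of the reduced Hilbert scheme of $X$. This is trivial for $j=0$.

Suppose some disc $C_\tau$ in $H_j$, through a point of $V$, does not keep $Z_0$. Then it moves some component of $Z_0$. At a general algebraic point $p\in\Xo$ of that component, its normal displacement has a leading term $\tau^e\rho$ with $\rho(p)\ne0$. Let $\Pi$ be spanned by $T_pZ_0$ and $\rho(p)$.

Proposition \ref{tail} gives a tail $R_{j+1}$ through $p$, transverse to $\Pi$ and otherwise missing $Z_0\cup R_1\cup\dots\cup R_j$, with $ds\ne0$ on its first order deformation. Take it long enough for Proposition \ref{cut} to apply to the compact family of curves $C_v\cup R_1\cup\dots\cup R_j$. Then our requirement holds for $j+1$. By transversality to $\Pi$, the curve $C_\tau$ misses $R_{j+1}$ for small $\tau\ne0$. So $H_{j+1}\subsetneq H_j$.

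The $H_j$ are Zariski closed, so the process stops. At that stage Lemma \ref{fix} shows that $H_j=V$ near $V$. Then (\ref{ind}) is an injective local isomorphism from $V$ to the reduced Hilbert scheme. As $V$ is projective and connected, it is an isomorphism onto a connected component. This proves the first statement.

By Lemma \ref{bundle}, the corresponding component of the Hilbert scheme embeds as an open subscheme of the Gieseker moduli space, consisting of slope-stable bundles. It is projective, so it is also closed. \hfill$\square$

\section{Nilpotents are necessary}

We prove Theorem \ref{quad}. Suppose a quadric $Q$ of dimension $n\ge5$ is such a component, and write $T$ for its tangent bundle. Since $\mathrm{Br}(Q)=0$ there is a universal sheaf $\mathcal E$. Let $\pi$ be the projection to $Q$. Then $\mathcal A=R\pi_*R\mathcal Hom(\mathcal E,\mathcal E)$ is an associative algebra in the derived category of $Q$. By smoothness and Serre duality, its cohomology sheaves in degrees $0,1,2,3$ are $\OO,T,T^*,\OO$.

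The Atiyah class of $\mathcal E$ along $Q$ is a map $\kappa\colon T[-1]\to\mathcal A$ inducing the Kodaira-Spencer isomorphism. So $\mathcal B=\tau_{\le1}\mathcal A\cong\OO\oplus T[-1]$. By the Leibniz rule, the Atiyah class $T[-1]\otimes\mathcal A\to\mathcal A$ of $\mathcal A$ is the commutator with $\kappa$.

No positive tensor power of $T^*$ has a section. Therefore
$$\mathrm{Hom}(\mathcal B^{\otimes2},\tau_{\ge2}\mathcal A)=\mathrm{Hom}(T^{\otimes2},T^*)=0,$$
$$\mathrm{Hom}(\mathcal B^{\otimes3},(\tau_{\ge2}\mathcal A)[-1])=\mathrm{Hom}(T^{\otimes3},T^*)=0.$$
By the first vanishing, the product lifts to $\mathcal B$, uniquely for degree reasons. By the second, the lift is associative. Let $\mu\in H^1(T^*\otimes T^*\otimes T)$ be its component $T[-1]^{\otimes2}\to T[-1]$. By naturality of Atiyah classes, the symmetric part of $\mu$ is a nonzero multiple of the Atiyah class of $T$. Associativity gives
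\begin{equation}\label{ass}
\mu(\mu(x,y),z)\ \equiv\ \pm\,\mu(x,\mu(y,z))
\end{equation}
in $H^2$ of the quotient of $T^{*\otimes3}\otimes T$ by the tensors $\theta(x,y)z+\theta'(y,z)x$. The sign will not matter.

For $n\ge5$ we have $H^0(\Omega_Q^2(2))=0=H^1(\Omega_Q^2(1))$ and $h^2(\Omega_Q^2)=1$ [Sn]. The normal and Euler sequences then give $h^1(\Omega^2_Q\otimes T)\le1$. Now $Q$ is a Hermitian symmetric space, so invariant forms are parallel, hence harmonic. Identify $(0,1)$-vectors with covectors $\xi$. Let $q$ be the conformal quadratic form on $T$, and define $\xi^\sharp$ by $q(\xi^\sharp,\cdot)=\xi$.

The form $\xi(x)y-\xi(y)x$ spans $H^1(\Omega^2_Q\otimes T)$. The curvature of $T$ is a multiple of $\xi(x)y+\xi(y)x-q(x,y)\xi^\sharp$. So $\mu$ is represented by
$$\mu_\xi(x,y)=a\,\xi(x)y+b\,\xi(y)x+c\,q(x,y)\xi^\sharp,\qquad a+b=-2c\ne0,$$
and (\ref{ass}), being an identity between invariant forms, holds pointwise.

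Choose $x,y$ spanning a nondegenerate plane, with $q(x,y)=1$. Choose independent vectors $z,\xi^\sharp,\eta^\sharp$ orthogonal to that plane, with $\eta(z)=1$. Evaluate (\ref{ass}) on $\xi\wedge\eta$ and take the coefficient of $\xi^\sharp$. This gives $c(c-b)=\pm bc$. Exchanging the first and third arguments gives $c(c-a)=\pm ac$, with the same sign. The minus sign forces $c=0$. The plus sign forces $a+b=c$. Both contradict $a+b=-2c\ne0$. \hfill$\square$

\end{document}
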